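\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\D}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathsf{G}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Universality in the two matrix model with arbitrary polynomial potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the eigenvalues of $M_1$ in the Hermitian two matrix model
\[
Z_n^{-1}\exp\left(-n\tr\left(V(M_1)+W(M_2)-\tau M_1M_2\right)\right)\D M_1\D M_2
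\]
for all real polynomials $V$, $W$ and all $\tau\neq0$ for which the model is defined. We prove that the mean density converges uniformly, that the correlation kernel tends to the sine kernel wherever the limiting density is positive, and that, with an $n$-dependent centering, it tends to the Airy kernel at every endpoint that is a simple branch point of the spectral curve. This removes the assumptions of Duits, Kuijlaars and Mo that $W$ is quartic and that both potentials are even. The bulk result extends to non-polynomial potentials and to the matrix model with an arbitrary bounded external source. The proofs combine loop equations with a variance identity valid in every polynomial ensemble.
\end{abstract}

\section{Introduction}
\subsection{The two matrix model and biorthogonal polynomials}

We consider pairs of $n\times n$ Hermitian matrices with the law
\begin{equation}\label{eq:model}
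Z_n^{-1}\exp\left(-n\tr\left(V(M_1)+W(M_2)-\tau M_1M_2\right)\right)\D M_1\D M_2,\qquad \tau\in\R\setminus\{0\}.
\end{equation}
Unless stated otherwise, $V$ and $W$ are real polynomials of positive even degree with positive leading coefficients, and $V''W''>\tau^2$ if both are quadratic. These are the conditions for $Z_n$ to be finite. They give constants $a,b,C>0$ with
\begin{equation}\label{eq:growth}
xV'(x)\geq ax^2-C,\qquad yW'(y)\geq by^2-C,\qquad ab>\tau^2.
\end{equation}

Let $p_j$, $q_j$ be the monic biorthogonal polynomials of degree $j$ \cite{EMc},
\[
\iint p_j(x)q_l(y)e^{-n(V(x)+W(y)-\tau xy)}\D x\D y=h_j\delta_{jl}.
\]
By \cite{EM}, the $m$-point correlation function of the eigenvalues of $M_1$ equals $\det(K_n(x_i,x_j))_{i,j=1}^m$, where
\begin{equation}\label{eq:kernel}
K_n(x_1,x_2)=\sum_{j=0}^{n-1}\frac{p_j(x_1)}{h_j}\int q_j(y)e^{-n(V(x_2)+W(y)-\tau x_2y)}\D y .
\end{equation}
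This is the kernel called $K_{11}^n$ in \cite{Mo}. Our aim is to find its scaling limits.

We need one asymptotic result from the literature: \emph{the mean eigenvalue distribution of $M_1$ converges weakly to a probability measure $\mu$.} When both degrees are at least four this is due to Guionnet \cite[Theorem 1.1]{Gui}. If $W$ is quadratic, then $M_1$ follows a one matrix model. If $V$ is quadratic, then $M_2$ does, and $M_1$ is an affine function of $M_2$ plus an independent GUE matrix. In these two cases the convergence is classical \cite{AGZ}.

\subsection{Rigorous results for quartic potentials and weak coupling}

Duits and Kuijlaars \cite{DK} obtained the sine and Airy limits of $K_n$ for $W(y)=y^4/4$ and even $V$ in the one-cut regular case, by a steepest descent analysis of a $4\times4$ Riemann-Hilbert problem. Mo \cite{Mo} allowed any number of cuts. Duits, Kuijlaars and Mo \cite{DKM} then treated every even quartic $W$, again with $V$ even. These three papers assume that a vector equilibrium problem is regular, and take $n$ divisible by $3$. A critical point of the quartic/quadratic model was analyzed in \cite{DG}. Extending the analysis to potentials that are not even, or to $\deg W>4$, is listed among the open problems in \cite{DKM2}. In a different direction, Figalli and Guionnet \cite{FG} used transport maps to prove universality in several matrix models that are small perturbations of decoupled models with convex potentials.

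Freezing $M_2$ gives the matrix model with external source. There universality was predicted by Zinn-Justin \cite{ZJ}. It has been proved for quadratic $V$ (see \cite{Sh}) and, under assumptions on $V$, for special sources such as those with two eigenvalues \cite{BDK} or with equally spaced eigenvalues \cite{CW}.

\section{Statement of results}

Let $\C_+$ be the open upper half plane and write $\langle X\rangle=n^{-1}\tr X$. Put
\[
A=M_1,\qquad B=\tau M_2,\qquad U(y)=W(y/\tau),
\]
so that $(A,B)$ has density proportional to $e^{-n\tr(V(A)+U(B)-AB)}$. Following Eynard \cite{Ey}, we introduce the random real polynomial
\begin{equation}\label{eq:P}
\mathbf P(x,y)=(V'(x)-y)(U'(y)-x)+1-\left\langle\frac{V'(x)-V'(A)}{x-A}\,\frac{U'(y)-U'(B)}{y-B}\right\rangle
\end{equation}
and its mean $P_n=\E\mathbf P$. For $z\in\C_+$ let
\[
g(z)=\int\frac{\D\mu(t)}{z-t},\qquad \xi(z)=V'(z)-g(z).
\]
Our first result concerns the global distribution.

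\begin{theorem}\label{thm:density}
The polynomials $P_n$ converge to a polynomial $P$, and $P(z,\xi(z))=0$. The function $g$ extends continuously to $\overline{\C_+}$. Write $g(x)=\alpha(x)-i\pi\rho(x)$ for $x\in\R$, so that $\rho$ is the density of $\mu$. Then $\{\rho>0\}$ is a finite union of bounded intervals, and
\[
\lim_{n\to\infty}\frac1nK_n(x,x)=\rho(x)\qquad\text{uniformly for }x\in\R .
\]
\end{theorem}

The curve $P=0$ is called the spectral curve.

\begin{definition}\label{de:edge}
A point $x^*\in\R$ is a regular edge if $y^*=\xi(x^*)$ is real and, at $(x^*,y^*)$,
\[
\partial_yP=0,\qquad \partial_xP\neq0,\qquad \partial_y^2P\neq0 .
\]
We then define $\sigma\in\{\pm1\}$ and $\varphi>0$ by $\sigma\varphi^2=-2\partial_xP/\partial_y^2P$.
\end{definition}

Near such a point, $\rho(x)=0$ for $\sigma(x-x^*)\geq0$, and $\rho(x)\sim\frac{\varphi}{\pi}|x-x^*|^{1/2}$ on the other side. Conversely, an endpoint where $\rho$ vanishes like a square root is a regular edge as soon as the root $y^*$ of $P(x^*,\cdot)$ has multiplicity at most two. Indeed, a simple root, or a double root with $\partial_xP=0$, would give $\xi(x)-y^*=O(x-x^*)$.

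At a regular edge the implicit function theorem shows that, for large $n$, the equations
\begin{equation}\label{eq:xn}
P_n(x_n,y_n)=\partial_yP_n(x_n,y_n)=0
\end{equation}
have exactly one solution near $(x^*,y^*)$. It is real and tends to $(x^*,y^*)$. We can now state the main result.

\begin{theorem}\label{thm:main}
The following limits hold as $n\to\infty$, uniformly for $u,v$ in compact subsets of $\R$.
\begin{enumerate}
\item Uniformly for $x$ in compact subsets of $\R$,
\begin{equation}\label{eq:sine}
\frac{e^{-\alpha(x)(u-v)}}{n}K_n\left(x+\frac un,x+\frac vn\right)\to\frac{\sin(\pi\rho(x)(u-v))}{\pi(u-v)} .
\end{equation}
\item Let $x^*$ be a regular edge and let $(x_n,y_n)$ be given by \eqref{eq:xn}. Put $\ell=(n\varphi)^{-2/3}$ and $\beta_n=\sigma n\ell\,(V'(x_n)-y_n)$. Then
\begin{equation}\label{eq:airy}
\ell e^{-\beta_n(u-v)}K_n(x_n+\sigma\ell u,x_n+\sigma\ell v)\to\frac{\Ai(u)\Ai'(v)-\Ai'(u)\Ai(v)}{u-v}.
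\end{equation}
\end{enumerate}
\end{theorem}

The exponential factors cancel in all correlation functions. Part 1 has no regularity hypothesis, and the hypothesis of part 2 concerns only the point $x^*$. Since the assumptions on $V$ and $W$ are symmetric, the same results hold for $M_2$. Here are two families of regular edges.

\begin{proposition}\label{pro:examples}
\begin{enumerate}
\item If $W(y)=y^4/4$, $\tau>0$, and $V$ is even and regular in the sense of \cite{Mo}, then all endpoints of the support of $\mu$ are regular edges.
\item Let $V$, $W$ be arbitrary. Let $x_0$ be an endpoint at which the density of the one matrix equilibrium measure $\mu_V$ of $V$ vanishes like a square root, and suppose $V'(x_0)\neq0$. Then for all small $\tau\neq0$ there is a regular edge, which tends to $x_0$ as $\tau\to0$.
\end{enumerate}
\end{proposition}

\begin{remark}
In the setting of \cite{Mo} the Airy limit is known with $x^*$ in place of $x_n$. In general we prove only that $x_n\to x^*$, without a rate. We make no claim at the edge scale about endpoints that are not regular.
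\end{remark}

In the bulk the potentials need not be polynomials.

\begin{theorem}\label{thm:general}
Let $V\in C^2(\R)$, with $V''$ of at most polynomial growth. Consider either
\begin{enumerate}
\item the model \eqref{eq:model}, where $W\in C^1(\R)$, $W'$ has at most polynomial growth and \eqref{eq:growth} holds; or
\item the density proportional to $e^{-n\tr(V(A)-AB)}$, where $B=B_n$ is a deterministic Hermitian matrix with $\sup_n\|B_n\|<\infty$, and $xV'(x)\geq ax^2-C$ with $a>0$.
\end{enumerate}
Let $K_n$ be the kernel \eqref{eq:pe} of the eigenvalues of $A$. Suppose that their mean distribution converges to $\mu$ along some sequence of $n$. Then $\mu$ has a continuous density $\rho$. Along that sequence \eqref{eq:sine} holds locally uniformly on $\{\rho>0\}$, with $\alpha(x)=\re g(x+i0)$.
\end{theorem}

We do not use a Riemann-Hilbert problem. The kernel is recovered from the mean ratio of two characteristic polynomials. The starting point is a determinantal formula for such ratios, due to Akemann, Strahov and W\"urfel \cite{ASW} and building on \cite{BOS}. In Section \ref{se:ratio} we show that it forces concentration of the resolvent down to the microscopic scale in every polynomial ensemble. In Section \ref{se:loop} this turns the loop equations of \cite{Ey} into a local law, and in Section \ref{se:compact} it gives compactness of the rescaled kernels.

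Two further ideas come from elsewhere. In the bulk we prove translation invariance by a Mermin-Wagner argument. Such arguments for particle systems go back to Fr\"ohlich and Pfister \cite{FP}, and one was applied to the one-dimensional log-gas by Chabredier and Lebl\'e \cite{CL}. At the edge we reach a pair of linear differential equations. It is the simplest case of the systems through which Bourgade and Huang \cite{BH} show that loop equations characterize the sine and Airy processes. We solve this pair directly, and no theorem from \cite{FP,CL,BH} is used.

Below, $\|\cdot\|_p$ is the $L^p$ norm of a random variable, $\Var X=\E|X-\E X|^2$, and $f[s,t]=(f(s)-f(t))/(s-t)$, with $f[s,s]=f'(s)$. Constants do not depend on $n$.

\section{Polynomial ensembles and ratios of characteristic polynomials}\label{se:ratio}

By a polynomial ensemble we mean a probability density on $\R^n$, with its associated kernel, of the form
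\begin{equation}\label{eq:pe}
\frac1{n!}\det\left(\lambda_i^{j-1}\right)_{i,j=1}^n\det\left(\psi_{j-1}(\lambda_i)\right)_{i,j=1}^n,\qquad K_n(x,y)=\sum_{j=0}^{n-1}x^j\psi_j(y).
\end{equation}
Here the $\psi_j$ are real, continuous and rapidly decreasing, and $\int t^j\psi_l(t)\D t=\delta_{jl}$ for $0\leq j,l<n$. A change of basis brings \eqref{eq:kernel} to this form. By the Harish-Chandra-Itzykson-Zuber formula, both models in Theorem \ref{thm:general} also give polynomial ensembles. The class is invariant under real affine changes of variable.

For $z\in\C$ and $w\notin\R$ put
\[
\Phi(z,w)=\prod_{i=1}^n\frac{z-\lambda_i}{w-\lambda_i},\qquad R=\E\Phi,\qquad S(w)=\sum_{i=1}^n\frac1{w-\lambda_i},\qquad s=\E S .
\]
The next lemma is known \cite{DF,ASW}. We include its short proof.

\begin{lemma}
For distinct points $z_1,\dots,z_k\in\C$ and $w_1,\dots,w_k\notin\R$,
\begin{equation}\label{eq:det}
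\det\left(\frac1{z_i-w_j}\right)\E\prod_{i=1}^k\Phi(z_i,w_i)=\det\left(\frac{R(z_i,w_j)}{z_i-w_j}\right).
\end{equation}
Moreover, for real $y\neq z$,
\begin{equation}\label{eq:jump}
K_n(z,y)=\lim_{\eta\downarrow0}\frac{R(z,y-i\eta)-R(z,y+i\eta)}{2\pi i(z-y)} .
\end{equation}
\end{lemma}

\begin{proof}
The Cauchy-Vandermonde determinant with rows
\[
\left(1,t,\dots,t^{n-1},\frac1{t-w_1},\dots,\frac1{t-w_k}\right),\qquad t=\lambda_1,\dots,\lambda_n,z_1,\dots,z_k,
\]
equals $\det(\lambda_i^{j-1})\det((z_i-w_j)^{-1})\prod_i\Phi(z_i,w_i)$. Multiply it by $\det(\psi_{j-1}(\lambda_i))/n!$ and integrate over the $\lambda_i$. The first $n$ rows are replaced by their integrals against $\psi_0,\dots,\psi_{n-1}$, so the upper left block becomes the identity. Its Schur complement has the entries
\[
\frac1{z_i-w_j}+\int\frac{K_n(z_i,t)}{w_j-t}\D t .
\]
The case $k=1$ identifies this with $R(z_i,w_j)/(z_i-w_j)$. Both claims follow.
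\end{proof}

\begin{proposition}\label{pro:conc}
In every polynomial ensemble, for $z,w\in\C_+$,
\begin{align}
\Var\Phi(z,w)&=\frac{|z-w|^2}{4\im z\im w}\left(|R(z,w)|^2-|R(\bar z,w)|^2\right),\label{eq:var}\\
|\partial_zR(z,w)-s(z)R(z,w)|&\leq\frac{|z-w|}{4(\im z)^{3/2}(\im w)^{1/2}}|R(z,w)|.\label{eq:logder}
\end{align}
For $1\leq p<\infty$ and compact $\mathcal K\subset\C_+$ there are constants, independent of the ensemble, such that
\begin{align}
\left\|\Phi(z,w)\exp\left(-\int_w^zs(t)\D t\right)\right\|_p&\leq C_{p,\mathcal K},&& z,w\in\mathcal K,\label{eq:Phip}\\
\|S(z)-s(z)\|_p&\leq C_p/\im z,&& z\in\C_+.\label{eq:Sp}
\end{align}
\end{proposition}

\begin{proof}
For the two pairs $(z,w)$ and $(\bar z,\bar w)$, formula \eqref{eq:det} reads
\[
\left(\frac1{|z-w|^2}-\frac1{|z-\bar w|^2}\right)\E|\Phi(z,w)|^2=\frac{|R(z,w)|^2}{|z-w|^2}-\frac{|R(\bar z,w)|^2}{|z-\bar w|^2}.
\]
Since $|z-\bar w|^2-|z-w|^2=4\im z\im w$, this is \eqref{eq:var}. Dividing \eqref{eq:var} by $|z-w|^2$ and letting $z\to w$ gives $\Var S(w)\leq(2\im w)^{-2}$. Now $\partial_zR-s(z)R=\E[(\Phi-R)(S(z)-s(z))]$, so \eqref{eq:logder} follows from the Cauchy-Schwarz inequality.

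Let $\Theta$ be a primitive of $s$ on $\C_+$, extended by $\Theta(\bar z)=\overline{\Theta(z)}$, and put $\Psi(z,w)=e^{\Theta(w)-\Theta(z)}\Phi(z,w)$. In the rest of this proof all bounds are independent of the ensemble. By \eqref{eq:logder}, $\Psi(w,w)=1$ and Gronwall's inequality, $\E\Psi$ is locally bounded on $\C_+^2$. By \eqref{eq:var}, $|R(\bar z,w)|\leq|R(z,w)|$ there, so $\E\Psi$ is locally bounded on $(\C\setminus\R)^2$.

Formula \eqref{eq:det} remains true with $\Psi$ and $\E\Psi$ in place of $\Phi$ and $R$. Multiplying it by $\prod_{i,j}(z_i-w_j)$, we see that
\[
\prod_{i<j}(z_i-z_j)(w_i-w_j)\cdot\E\prod_{i=1}^k\Psi(z_i,w_i)
\]
is locally bounded on $(\C\setminus\R)^{2k}$. Each point is the center of a small polydisc whose distinguished boundary avoids the sets $z_i=z_j$ and $w_i=w_j$. By the maximum principle, the expectation alone is therefore locally bounded. Taking half of the pairs equal to $(z,w)$ and half equal to $(\bar z,\bar w)$ proves \eqref{eq:Phip}.

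Finally, $S(i)-s(i)=\partial_z\Psi(i,i)$, so Cauchy's formula gives \eqref{eq:Sp} at $z=i$. Affine invariance gives it at every $z$.
\end{proof}

\section{Loop equations and the spectral curve}\label{se:loop}

In this section we construct the spectral curve and control the mean resolvent at distance of order $1/n$ from the real axis.

\subsection{Integration by parts}

\begin{lemma}\label{le:norm}
We have $\E\|M_i\|^{2n}\leq C^{2n}$ for $i=1,2$. Hence $\|A\|$ and $\|B\|$ are bounded in every $L^p$, and $\mathbb P(\|A\|+\|B\|>L_0)\leq e^{-n}$ for some $L_0$.
\end{lemma}

\begin{proof}
Fix a unit vector $e$, and let $\Pi=ee^*$ and $Q=(e^*M_1e)^2+(e^*M_2e)^2$. The vector field $(\Pi M_1+M_1\Pi,\ \Pi M_2+M_2\Pi)$ has divergence $4n$, and the derivative of $Q$ along it is $4Q$. The derivative of $n\tr(V(M_1)+W(M_2)-\tau M_1M_2)$ is
\[
2n\,e^*\big(M_1V'(M_1)+M_2W'(M_2)-\tau M_1M_2-\tau M_2M_1\big)e .
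\]
By \eqref{eq:growth} this is at least $2n(c|M_1e|^2+c|M_2e|^2-C)\geq2n(cQ-C)$, with $c>0$. Integration by parts gives
\[
2n\,\E[Q^k(cQ-C)]\leq(4n+4k)\E Q^k .
\]
Using this for $k=0,\dots,n-1$ we get $\E Q^n\leq C^n$. The unit sphere has a $\frac14$-net of at most $9^{2n}$ points, and $\|M_i\|\leq2\max|e^*M_ie|$ over this net. This proves the first claim. The others follow from the inequalities of H\"older and Markov.
\end{proof}

Given $B$, the matrix $A$ has density proportional to $e^{-H}$, where $H=n\tr(V(A)-AB)$. For the inner product $\tr XY$, the Hessian of $H$ has norm at most $n\Lambda$, where $\Lambda=\max_{|t|\leq\|A\|}|V''(t)|$ is bounded in every $L^p$.

We regard a complex matrix $\Xi=\Xi(A,B)$ as a complex vector field in the variable $A$. Let $\partial_\Xi$ be the derivative along it, let $D\Xi$ be its Jacobian, and put $\delta(\Xi)=\operatorname{div}\Xi-\partial_\Xi H$.

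\begin{lemma}\label{le:ibp}
If $F$ and $\Xi$ are smooth and grow at most polynomially, together with their derivatives, then
\begin{align}
\E[F\delta(\Xi)]&=-\E[\partial_\Xi F],\label{eq:ibp}\\
\E|\delta(\Xi)|^2&\leq\E\left[\|D\Xi\|_{HS}^2+n\Lambda\tr\Xi\Xi^*\right].\label{eq:div}
\end{align}
\end{lemma}

\begin{proof}
The first identity is integration by parts. Use it with $F=\overline{\delta(\Xi)}$ and integrate by parts once more. In orthonormal coordinates this gives the standard identity
\[
\E|\delta(\Xi)|^2=\E\sum_{i,j}\left(\partial_j\Xi_i\,\partial_i\overline{\Xi_j}+\Xi_i\overline{\Xi_j}\,\partial_i\partial_jH\right),
\]
which implies \eqref{eq:div}.
\end{proof}

When applying the lemma we use that the map $X\mapsto N_1XN_2$ has trace $\tr N_1\tr N_2$ and Hilbert-Schmidt norm $\|N_1\|_{HS}\|N_2\|_{HS}$.

\begin{lemma}\label{le:moments}
Let $m_{j,k}=\langle A^jB^k\rangle$. Then $\E m_{j,k}$ converges and $\|m_{j,k}-\E m_{j,k}\|_2=O(1/n)$. In particular $P_n$ converges to a polynomial $P$.
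\end{lemma}

\begin{proof}
A function $f\in C_c^\infty(\R)$ has a compactly supported extension $\tilde f$ to $\C$ with $|\bar\partial\tilde f(z)|\leq C|\im z|$, and $\tr f(A)=-\pi^{-1}\int\bar\partial\tilde f(z)S(z)\D^2z$. By \eqref{eq:Sp}, $\Var\tr f(A)$ is bounded. Take $f(t)=t^j$ on $[-L_0,L_0]$. Lemma \ref{le:norm} and the weak convergence to $\mu$ then prove the case $k=0$. Next,
\[
n^{-2}\delta(A^jB^k)=\sum_{l=0}^{j-1}m_{l,0}\,m_{j-1-l,k}-\langle V'(A)A^jB^k\rangle+m_{j,k+1}.
\]
The left side is $O(1/n)$ in $L^2$ by \eqref{eq:div}. Each factor on the right is bounded in every $L^p$, and is bounded by a constant outside an event of probability $e^{-n}$. Both claims follow by induction on $k$.
\end{proof}

\subsection{The spectral curve and the local law}

Write $U'(y)=\sum_{k=0}^dc_ky^k$ with $c_d\neq0$. For $z\in\C_+$ put $\G_z=(z-A)^{-1}$ and
\begin{gather*}
G(z)=\langle\G_z\rangle,\qquad Y=Y(z)=V'(z)-G(z),\qquad \xi_n(z)=\E Y(z),\\
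T_k(z)=\langle\G_zB^k\rangle,\qquad \gamma_k(z)=\langle(V'(z)-V'(A))\G_zB^k\rangle .
\end{gather*}
The $\gamma_k$ are polynomials in $z$ whose coefficients are linear in the $m_{j,k}$. For the vector field $\Xi_k=\G_zB^k$ we find
\[
X_k:=n^{-2}\delta(\Xi_k)=T_{k+1}-YT_k+\gamma_k .
\]
Define polynomials by $t_0(z,y)=V'(z)-y$ and $t_{k+1}=yt_k-\gamma_k(z)$. By induction,
\begin{equation}\label{eq:Tk}
T_k(z)=t_k(z,Y)+\sum_{j<k}Y^{k-1-j}X_j .
\end{equation}
Comparison with \eqref{eq:P} shows that $\mathbf P=\sum_kc_kt_k-zt_0+1$.

For a function $F$ of $A$, integration by parts in $B$ gives
\[
0=\E[F\langle\G_z(U'(B)-A)\rangle]=\E\Big[F\Big(\sum_kc_kT_k-zT_0+1\Big)\Big].
\]
Insert \eqref{eq:Tk} and apply \eqref{eq:ibp}. With $\omega_j(y)=\sum_{k>j}c_ky^{k-1-j}$, we obtain the loop equation
\begin{equation}\label{eq:loop}
\E[F\,\mathbf P(z,Y)]=\frac1{n^2}\sum_{j<d}\E\left[\partial_{\Xi_j}\big(F\omega_j(Y)\big)\right].
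\end{equation}

\begin{lemma}\label{le:curve}
For $z$ in a bounded set with $\eta=\im z\geq1/n$,
\begin{equation}\label{eq:approx}
|\xi_n(z)|\leq C,\qquad |P_n(z,\xi_n(z))|\leq C(n\eta)^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:Sp}, $\|Y-\xi_n\|_p\leq C_p/(n\eta)$. Put $M=1+|\xi_n(z)|$. We have
\begin{equation}\label{eq:dY}
|\partial_{\Xi_j}Y|=|\langle\G_z^3B^j\rangle|\leq\|B\|^j\eta^{-2}|\im G(z)|.
\end{equation}
So \eqref{eq:loop} with $F=1$ gives $|\E\mathbf P(z,Y)|\leq CM^d(n\eta)^{-2}$.

Expand $\mathbf P(z,Y)$ in powers of $Y-\xi_n$. The mean of the linear term is $\E[\partial_y(\mathbf P-P_n)(z,\xi_n)\,(Y-\xi_n)]$, which is $O(M^dn^{-2}\eta^{-1})$ by Lemma \ref{le:moments}. The higher terms contribute $O(M^d(n\eta)^{-2})$. Hence $|P_n(z,\xi_n)|\leq CM^d(n\eta)^{-2}$. The polynomial $P_n(z,\cdot)$ has bounded coefficients and leading term $-c_dy^{d+1}$, so $M$ is bounded.
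\end{proof}

Letting $n\to\infty$ at fixed $z$, we see that $\xi$ is bounded on bounded sets and that $P(z,\xi(z))=0$.

\begin{definition}
The local law holds at $x^*\in\R$ with value $g^*$ if for every $\varepsilon>0$ there are $\varepsilon',L>0$ such that, for all large $n$,
\[
|\E G(z)-g^*|\leq\varepsilon\quad\text{on}\quad\Omega_n=\{z:\ |z-x^*|<\varepsilon',\ \im z\geq L/n\}.
\]
\end{definition}

Note that the local law implies $g(z)\to g^*$ as $z\to x^*$ in $\C_+$.

\begin{proposition}\label{pro:local}
The function $g$ extends continuously to $\overline{\C_+}$, and the local law holds at every $x^*\in\R$ with value $g(x^*)$. The set $\{\rho>0\}$ is a finite union of bounded intervals.
\end{proposition}

\begin{proof}
Let $y^*$ be a limit point of $\xi(z)$ as $z\to x^*$ in $\C_+$. Choose an arbitrarily small circle $\Gamma$ around $y^*$ on which $P(x^*,\cdot)$ has no zeros. For small $\varepsilon'$ and large $n$, we have $|P_n(z,y)|\geq c>0$ whenever $y\in\Gamma$ and $|z-x^*|<\varepsilon'$. If $L$ is large, \eqref{eq:approx} shows that $\xi_n(\Omega_n)$ does not meet $\Gamma$.

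Fix $z_0\in\C_+$ with $|z_0-x^*|<\varepsilon'$ and $\xi(z_0)$ inside $\Gamma$. For large $n$, $z_0\in\Omega_n$ and $\xi_n(z_0)$ is inside $\Gamma$. As $\Omega_n$ is connected, all of $\xi_n(\Omega_n)$ is inside $\Gamma$. This is the local law with value $V'(x^*)-y^*$. Thus $g$ has a limit at each real point, and so extends continuously.

Finally, consider the product of the distinct irreducible factors of $P$ in $\R[x,y]$. Its discriminant in $y$ has finitely many zeros. On a real interval free of them, $\xi$ is a simple root of a real polynomial, so it is either always real or never real. Since $\pi\rho=\im\xi$ on $\R$ and $\mu$ is supported in $[-L_0,L_0]$, the last claim follows.
\end{proof}

\section{Construction of the scaling limits}\label{se:compact}

We now prove a compactness statement that serves both in the bulk and at the edge. Let $x_n$, $\beta_n$ be real, and let $\ell=\ell_n>0$ with $n\ell^2$ bounded. Put $\hat A=(A-x_n)/\ell$ and call its eigenvalues $\hat\lambda_i$. From now on we use the rescaled quantities
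\begin{gather*}
S(u)=\tr(u-\hat A)^{-1}-\beta_n,\qquad \phi=\phi(u,v)=e^{-\beta_n(u-v)}\frac{\det(u-\hat A)}{\det(v-\hat A)},\\
s_n=\E S,\qquad r_n=\E\phi,\qquad k_n(u,v)=\ell e^{-\beta_n(u-v)}K_n(x_n+\ell u,x_n+\ell v).
\end{gather*}
Proposition \ref{pro:conc} holds for $\phi,r_n,S,s_n$, because $\beta_n$ cancels from each of its statements. We have $\partial_u\phi=S(u)\phi$ and $\partial_v\phi=-S(v)\phi$. We also set
\[
N(u)=\sum_i|u-\hat\lambda_i|^{-2}=-\im S(u)/\im u .
\]

Let $f(t)=\sum_jb_j(\zeta_j-t)^{-1}$ be a finite sum with $\zeta_j\notin\R$, and put $\delta_f=\delta(\ell f(\hat A))$. In an eigenbasis of $A$, the Jacobian of $\ell f(\hat A)$ multiplies the $(i,l)$ entry by $f[\hat\lambda_i,\hat\lambda_l]$. Lemma \ref{le:ibp} therefore gives
\begin{gather}
\E\Big[\phi\sum_jb_j\big(S[\zeta_j,u]-S[\zeta_j,v]\big)\Big]=-\E[\phi\,\delta_f],\label{eq:ward}\\
\E|\delta_f|^2\leq\E\sum_{i,l}\big|f[\hat\lambda_i,\hat\lambda_l]\big|^2+n\ell^2\,\E\Big[\Lambda\sum_i|f(\hat\lambda_i)|^2\Big].\label{eq:cost}
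\end{gather}

\begin{proposition}\label{pro:compact}
Suppose $s_n(u_0)$ is bounded for some $u_0\in\C_+$. Then $S(u)$ and $\phi(u,v)$ are bounded in every $L^p$, locally uniformly for $u,v\in\C_+$. Every subsequence has a further subsequence along which $s_n\to s$ on $\C_+$, $r_n\to r$ on $\C\times\overline{\C_+}$, and
\begin{equation}\label{eq:klim}
k_n(u,v)\to\frac{\overline{r(\bar u,v)}-r(u,v)}{2\pi i(u-v)}\qquad\text{on }\C\times\R,
\end{equation}
all locally uniformly.
\end{proposition}

\begin{proof}
By \eqref{eq:Sp}, $S(u_0)$ is bounded in every $L^p$. For $u$ in a bounded set and $t\in\R$ we have $|u-t|\geq c|\im u||u_0-t|$. Together with $|S[u,u_0]|^2\leq N(u)N(u_0)$, this gives
\begin{equation}\label{eq:SN}
|S(u)|+N(u)\leq C|\im u|^{-2}|S(u_0)| .
\end{equation}
The first claim follows from \eqref{eq:SN} and \eqref{eq:Phip}.

It remains to reach the real axis. Fix $M>0$, and let the real and imaginary parts of $u\notin\R$ and $v\in\C_+$ be at most $M$ in absolute value. With $f(t)=(u-t)^{-1}$, equation \eqref{eq:ward} becomes
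\[
\partial_vr_n=\E\Big[\phi\Big((u-v)\big(S'(u)+\delta_f\big)-S(u)\Big)\Big].
\]
Here $|S'(u)|\leq N(u)$, and $\E|\delta_f|^2\leq\E[N(u)^2+C\Lambda N(u)]$ by \eqref{eq:cost}. So \eqref{eq:SN} yields
\begin{equation}\label{eq:dv}
|\partial_vr_n(u,v)|\leq C|\im u|^{-2}\|\phi(u,v)\|_2 .
\end{equation}

First let $\im u=M$. By \eqref{eq:var}, $\|\phi\|_2\leq C(\im v)^{-1/2}|r_n|$. The factor $(\im v)^{-1/2}$ is integrable. Gronwall's inequality, applied downwards from $\im v=M$, shows that $r_n$ is bounded. Hence
\[
\|\phi(u,v)\|_2\leq C(\im v)^{-1/2}.
\]
Since $|\phi(u,v)|$ increases with $|\im u|$, this bound holds for all $|\im u|\leq M$.

On the circle $|u|=M$ we have $|u^2-M^2|=2M|\im u|$. By \eqref{eq:dv} and the maximum principle for the entire function $u\mapsto(u^2-M^2)^2\partial_vr_n(u,v)$,
\[
|\partial_vr_n(u,v)|\leq C(\im v)^{-1/2},\qquad|u|\leq M/2 .
\]
Thus the $r_n$ are uniformly bounded and uniformly H\"older continuous in $v$ up to the real axis. Cauchy's estimates give equicontinuity in $u$. As $M$ is arbitrary, the theorems of Arzel\`a-Ascoli and Montel provide the subsequence.

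By \eqref{eq:jump}, $2\pi i(u-v)k_n(u,v)=\overline{r_n(\bar u,v)}-r_n(u,v)$ for real $v$. Since $k_n$ is entire in $u$, the maximum principle gives \eqref{eq:klim}, also near $u=v$.
\end{proof}

A limit $r$ is entire in $u$ and continuous in $v$, so it is enough to identify it on $\C_+^2$.

\section{Translation invariance and the sine kernel}\label{se:bulk}

\begin{proposition}\label{pro:sine}
Suppose the local law holds at $x^*$ with value $g^*=\alpha^*-i\pi\rho^*$, and let $x_n\to x^*$ be any real sequence. Then, locally uniformly in $u,v\in\R$,
\[
\frac1nK_n\left(x_n+\frac un,x_n+\frac vn\right)\to e^{\alpha^*(u-v)}\frac{\sin(\pi\rho^*(u-v))}{\pi(u-v)} .
\]
\end{proposition}

\begin{proof}
Take $\ell=1/n$ and $\beta_n=0$, so that $S(u)=G(x_n+u/n)$. By the local law, Proposition \ref{pro:compact} applies, and each subsequential limit $(s,r)$ satisfies $s(u)\to g^*$ as $\im u\to\infty$. We work along such a subsequence.

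We approximate a translation by a vector field spread over many scales. For a large integer $J$, let
\[
f(t)=\frac1J\sum_{j=J+1}^{2J}\frac{\zeta_j}{\zeta_j-t},\qquad\zeta_j=2^ji .
\]
By \eqref{eq:Sp}, $\limsup_n\|S(\zeta_j)\|_2\leq C$ with $C$ independent of $j$ and $J$. Expanding the square, we find
\[
\sum_{i,l}\big|f[\hat\lambda_i,\hat\lambda_l]\big|^2=\frac1{J^2}\sum_{j,k}\zeta_j\bar\zeta_k\,S[\zeta_j,\bar\zeta_k]^2 .
\]
For fixed $J$ the last term of \eqref{eq:cost} is $O(1/n)$. Therefore
\[
\limsup_n\E|\delta_f|^2\leq\frac C{J^2}\sum_{j,k}\frac{2^{j+k}}{(2^j+2^k)^2}\leq\frac CJ .
\]

Fix $u,v\in\C_+$. We have
\[
\zeta\big(S[\zeta,u]-S[\zeta,v]\big)=\frac{\zeta S(v)}{\zeta-v}-\frac{\zeta S(u)}{\zeta-u}+\frac{\zeta(u-v)S(\zeta)}{(\zeta-u)(\zeta-v)} .
\]
For $\zeta=\zeta_j$ and large $n$, this is $S(v)-S(u)+O(2^{-j})$ in $L^2$. Letting $n\to\infty$ in \eqref{eq:ward} gives $|(\partial_u+\partial_v)r(u,v)|\leq CJ^{-1/2}$. As $J$ is arbitrary, $(\partial_u+\partial_v)r=0$.

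Since $r$ is holomorphic, $r$ and $\partial_ur$ are unchanged when $(u,v)$ is replaced by $(u+it,v+it)$ with $t>0$. Apply the limit of \eqref{eq:logder} at this point and let $t\to\infty$. The result is $\partial_ur=g^*r$. With $r(v,v)=1$ we get $r=e^{g^*(u-v)}$. This does not depend on the subsequence, and \eqref{eq:klim} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:density} and of part 1 of Theorem \ref{thm:main}]
Propositions \ref{pro:local} and \ref{pro:sine} apply to every convergent sequence $x_n$, and $\alpha$, $\rho$ are continuous. This proves \eqref{eq:sine} with the stated uniformity. Taking $u=v=0$ gives $n^{-1}K_n(x,x)\to\rho(x)$ on compact sets.

Let $x>L_0$. Apply \eqref{eq:ibp} to $\Xi=I$ and $F=\tr\chi(A)$, where $\chi$ is a smooth step function rising from $0$ to $1$ near $x$. By \eqref{eq:div}, $\|\delta(I)\|_2\leq Cn$, and by Lemma \ref{le:norm}, $\|F\|_2\leq ne^{-n/2}$. Thus $\int\chi'(t)K_n(t,t)\D t\leq Cn^2e^{-n/2}$. Letting $\chi'$ concentrate at $x$ gives the same bound for $K_n(x,x)$. The case $x<-L_0$ is symmetric, so the convergence is uniform on $\R$. The other assertions of Theorem \ref{thm:density} were proved in Section \ref{se:loop}.
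\end{proof}

\section{Regular edges and the Airy kernel}\label{se:edge}

We now prove part 2 of Theorem \ref{thm:main}. The reflection $(A,B)\mapsto(-A,-B)$ reduces it to the case $\sigma=1$. We use the notation of Section \ref{se:compact}, with $x_n$, $\ell$, $\beta_n$ as in the theorem, and put
\[
h=\frac1{n\ell},\qquad\kappa=\frac12\partial_y^2P(x^*,y^*)\neq0 .
\]
Then $h^2=\varphi^2\ell$ and $1/n=O(h^3)$. For fixed $\zeta\in\C_+$ and $z=x_n+\ell\zeta$,
\begin{equation}\label{eq:YS}
Y(z)=y_n-hS(\zeta)+O(h^2),
\end{equation}
where the error $V'(z)-V'(x_n)$ is deterministic.

\subsection{The limiting differential equations}

By \eqref{eq:xn} and $\partial_xP(x^*,y^*)=-\kappa\varphi^2$, Taylor's formula gives
\begin{equation}\label{eq:taylor}
P_n(z,y_n+t)=\kappa(t^2-h^2\zeta)+o(|t|^2+h^2),\qquad n\to\infty,\ t\to0 .
\end{equation}
By the local law we may take $t=\xi_n(z)-y_n=-hs_n(\zeta)+O(h^2)$. By \eqref{eq:approx}, the left side is then at most $Ch^2(\im\zeta)^{-2}$ in modulus. Hence $s_n(\zeta)$ is bounded and Proposition \ref{pro:compact} applies. Every subsequential limit $(s,r)$ satisfies
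\begin{equation}\label{eq:sasym}
|s(\zeta)^2-\zeta|\leq C(\im\zeta)^{-2},\qquad\im s(\zeta)\leq0,\qquad\zeta\in\C_+ .
\end{equation}
Along the subsequence, define the holomorphic function
\begin{equation}\label{eq:m}
m(u,v)=\lim_n\E\big[\phi\,S[u,v]\big]=\frac{\partial_ur+\partial_vr}{u-v},\qquad u,v\in\C_+ .
\end{equation}
On the diagonal, $m(v,v)=s'(v)$.

\begin{lemma}
On $\C_+^2$ we have
\begin{equation}\label{eq:pde}
\partial_u^2r=ur+m,\qquad\partial_v^2r=vr-m .
\end{equation}
\end{lemma}

\begin{proof}
Fix $u,v\in\C_+$ and $\zeta\in\C_+\setminus\{u,v\}$. We expand \eqref{eq:loop} with $F=\phi(u,v)$ to order $h^2$. Errors are estimated by H\"older's inequality, using that $\phi$, $S$, $Y$ and $\|B\|$ are bounded in every $L^p$.

By Lemma \ref{le:moments}, replacing $\mathbf P$ by $P_n$ costs $O(1/n)$. By \eqref{eq:YS} and the Taylor expansion of $P_n$ at $(x_n,y_n)$, the left side of \eqref{eq:loop} is
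\begin{equation}\label{eq:lhs}
\kappa h^2\,\E\big[\phi\,(S(\zeta)^2-\zeta)\big]+o(h^2).
\end{equation}

On the right side, the terms in which $Y$ is differentiated are $O(h^3)$, by \eqref{eq:dY} and $\im G(z)=h\im S(\zeta)$. For the other terms put $\hat T_j(\zeta)=T_j(x_n+\ell\zeta)$. The resolvent identity gives
\[
n^{-2}\partial_{\Xi_j}\phi=h\,\phi\,\big(\hat T_j[\zeta,u]-\hat T_j[\zeta,v]\big).
\]
Since $\tr\G_z\G_z^*=\ell^{-2}N(\zeta)$, inequality \eqref{eq:div} gives
\[
\E|X_j|^2\leq Cn^{-4}(\ell^{-4}+n\ell^{-2})\leq Ch^4 .
\]
Let $\tilde t_j=\E t_j$. From \eqref{eq:Tk}, \eqref{eq:YS} and Lemma \ref{le:moments},
\[
\hat T_j(\zeta)=\tilde t_j(x_n,y_n)-h\,\partial_y\tilde t_j(x_n,y_n)S(\zeta)+O(h^2)\quad\text{in }L^{3/2},
\]
and likewise at $u$ and $v$. So the right side of \eqref{eq:loop} is
\begin{equation}\label{eq:rhs}
-h^2\Big(\sum_{j<d}\omega_j(y_n)\partial_y\tilde t_j(x_n,y_n)\Big)\E\big[\phi\,(S[\zeta,u]-S[\zeta,v])\big]+O(h^3).
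\end{equation}

The recursion for $t_k$ gives $\partial_y^2t_k=2\sum_{j<k}y^{k-1-j}\partial_yt_j$, and hence $\partial_y^2\mathbf P=2\sum_j\omega_j\partial_yt_j$. The sum in \eqref{eq:rhs} is thus $\frac12\partial_y^2P_n(x_n,y_n)$, which tends to $\kappa$. Comparing \eqref{eq:lhs} and \eqref{eq:rhs},
\[
\E\Big[\phi\,\big(S(\zeta)^2-\zeta+S[\zeta,u]-S[\zeta,v]\big)\Big]\to0 .
\]
These functions of $\zeta$ are holomorphic and locally bounded on $\C_+$. By Vitali's theorem the limit also holds at $\zeta=u$ and $\zeta=v$. Since $\partial_u^2\phi=(S(u)^2+S'(u))\phi$ and $\partial_v^2\phi=(S(v)^2-S'(v))\phi$, these two cases are \eqref{eq:pde}.
\end{proof}

\subsection{Identification of the limit}

Apply $\partial_u-\partial_v$ to the identity $\partial_ur+\partial_vr=(u-v)m$ and use \eqref{eq:pde}. This gives
\begin{equation}\label{eq:rm}
r=\partial_um-\partial_vm .
\end{equation}
Applying $\partial_u+\partial_v$ to the first equation of \eqref{eq:pde}, we get
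\[
(u-v)\partial_u^2m+2\partial_um=r+u(u-v)m+\partial_um+\partial_vm .
\]
By \eqref{eq:rm} this reduces to $\partial_u^2m=um$. The second equation gives $\partial_v^2m=vm$ in the same way. Therefore
\[
m(u,v)=\sum_{j,k=0}^1b_{jk}f_j(u)f_k(v),\qquad f_0=\Ai,\quad f_1=\pi(\Bi-i\Ai),
\]
with constants $b_{jk}$. Here $f_0f_1'-f_0'f_1=1$ and $f_1(v)=2\pi e^{-\pi i/6}\Ai(e^{-2\pi i/3}v)$. As $v\to\infty$ along any ray in $\C_+$,
\[
f_0(v)\sim\frac{e^{-\frac23v^{3/2}}}{2\sqrt\pi\,v^{1/4}},\qquad f_1(v)\sim\frac{\sqrt\pi\,e^{\frac23v^{3/2}}}{v^{1/4}} .
\]

By \eqref{eq:sasym}, $s(v)=-v^{1/2}+O(|v|^{-5/2})$ in closed subsectors of $\C_+$. Cauchy's estimate then gives $m(v,v)=s'(v)\sim-\frac12v^{-1/2}$. On the ray $\arg v=\pi/6$ the function $f_1^2$ grows exponentially, so $b_{11}=0$. On the ray $\arg v=\pi/2$ the function $f_0^2$ does, so $b_{00}=0$. Since $f_0f_1\sim\frac12v^{-1/2}$, we have $b_{01}+b_{10}=-1$. Finally, $r(v,v)=1$ and \eqref{eq:rm} give $b_{10}-b_{01}=1$. Hence $m=-f_0(u)f_1(v)$ and
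\[
r(u,v)=\Ai(u)f_1'(v)-\Ai'(u)f_1(v).
\]
For real $u,v$, the limit in \eqref{eq:klim} is $-\im r(u,v)/(\pi(u-v))$, which is the Airy kernel. It does not depend on the subsequence, so Theorem \ref{thm:main} is proved.

\subsection{Examples of regular edges}

\begin{proof}[Proof of Proposition \ref{pro:examples}]
1. By \cite[Theorem 2]{Mo}, $\mu$ is the first component of the vector equilibrium measure $(\mu_1,\mu_2,\mu_3)$ used there. Its support is symmetric, so an endpoint $x^*$ is not $0$. By regularity, $\rho$ vanishes like a square root at $x^*$.

By \cite[Lemma 5.1]{DK}, restated as \cite[Lemma 1]{Mo}, $\xi$ continues to a connected four-sheeted Riemann surface. On the upper half of the fourth sheet it equals
\[
\int_\R\frac{\D\mu_3(t)}{z-t}+e^{4\pi i/3}\tau^{4/3}z^{1/3}.
\]
This is again a root of $P(z,\cdot)$, and its imaginary part stays below a negative constant as $z\to x^*$. So the real quartic $P(x^*,\cdot)$ has two non-real roots, and $y^*$ has multiplicity at most two. The discussion after Definition \ref{de:edge} applies.

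2. The proof of Lemma \ref{le:norm} bounds $\|M_1\|$ and $\|M_2\|$ uniformly for small $\tau$, including $\tau=0$. On the event where both norms are bounded, the density of \eqref{eq:model} with respect to the decoupled model is at most $e^{C|\tau|n^2}$; here Jensen's inequality bounds the normalization. In the decoupled model, a fixed deviation of the empirical measure of $M_1$ from $\mu_V$ has probability at most $e^{-cn^2}$ for large $n$ \cite[Section 2.6]{AGZ}. Hence $\mu\to\mu_V$ as $\tau\to0$.

Since $B=\tau M_2$ and $U(y)=W(y/\tau)$, formula \eqref{eq:P} now gives
\[
-\frac{P(x,y)}{c_d}\to y^{d-1}\left(y^2-V'(x)y+\int V'[x,t]\,\D\mu_V(t)\right),\qquad\tau\to0 .
\]
The second factor is the spectral curve of the one matrix model, and its discriminant has a simple zero at $x_0$. As $y_0=V'(x_0)/2\neq0$, the limit polynomial vanishes at $(x_0,y_0)$ and satisfies the three conditions of Definition \ref{de:edge} there. By the implicit function theorem, the same holds for $P$ at a real point $(x^*,y^*)$ that tends to $(x_0,y_0)$.

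Take a small circle around $y_0$. For $z$ near $x_0$ and $\tau$ small, $P(z,\cdot)$ has no root on it and exactly two roots inside. By connectedness, as in Proposition \ref{pro:local}, $\xi(z)$ is one of these two. Thus $\xi(x^*)=y^*$.
\end{proof}

\section{Non-polynomial potentials and external sources}

It remains to prove Theorem \ref{thm:general}. Lemma \ref{le:norm} holds for both models. In the second one we use the vector field $\Pi A+A\Pi$ alone and $Q=(e^*Ae)^2$. Section \ref{se:ratio}, Lemma \ref{le:ibp} and Propositions \ref{pro:compact} and \ref{pro:sine} do not use that the potentials are polynomials. So we only need a substitute for Proposition \ref{pro:local}.

Let $z=x+i\eta$, with $x$ in a bounded set and $1/n\leq\eta\leq1$. In this section we put
\[
Y=V'(x)-G(z),\qquad\xi_n(z)=\E Y,\qquad\xi(z)=V'(x)-g(z).
\]
All three lie in $\C_+$. For $y\in\C_+$ define
\[
\mathbf F(z,y)=y-V'(x)+\left\langle\theta_z(A)(y-B)^{-1}\right\rangle,\qquad\theta_z(t)=\frac{V'(x)-V'(t)}{z-t},
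\]
and $F_n=\E\mathbf F$. For real $z=x$ we read $\theta_x(t)=V'[x,t]$. Since $|\theta_z(t)|\leq C(1+|t|)^C$,
\begin{equation}\label{eq:Fbound}
|F_n(z,y)-y+V'(x)|\leq C/\im y .
\end{equation}

\begin{lemma}\label{le:F}
Let $\mathcal K\subset\C_+$ be compact. If $\xi_n(z)\in\mathcal K$, then $|F_n(z,\xi_n(z))|\leq C_{\mathcal K}/(n\eta)$.
\end{lemma}

\begin{proof}
A direct computation gives
\[
X(y):=n^{-2}\delta\big(\G_z(y-B)^{-1}\big)=\mathbf F(z,y)+(y-Y)\left(\langle\G_z(y-B)^{-1}\rangle-1\right).
\]
By the hypothesis and \eqref{eq:Sp}, $G(z)$ is bounded in every $L^p$. As $\tr\G_z\G_z^*=n|\im G(z)|/\eta$, inequality \eqref{eq:div} gives $\|X(y)\|_2\leq C/(n\eta\im y)$.

Let $\mathcal D$ be the disc with center $\xi_n(z)$ and radius $\frac13\im\xi_n(z)$. Since $X$ is holomorphic in $y$, Cauchy's formula gives $\|\sup_{\mathcal D}|X|\|_2\leq C/(n\eta)$. On the event $Y\in\mathcal D$ we have $\mathbf F(z,Y)=X(Y)$, and therefore
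\[
|\mathbf F(z,\xi_n)|\leq\sup_{\mathcal D}|X|+C(1+\|A\|)^C|Y-\xi_n| .
\]
The right side has mean $O(1/(n\eta))$. The complementary event has probability $O((n\eta)^{-2})$, and $\mathbf F(z,\xi_n)$ is bounded in $L^2$. The Cauchy-Schwarz inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $n\to\infty$ at fixed $z$. Lemma \ref{le:F} and \eqref{eq:Fbound} give $|g(z)||\im g(z)|\leq C$. In particular $\mu$ has no atoms.

Fix $x^*\in\R$ and suppose that $\im g(z)$ does not tend to $0$ as $z\to x^*$ in $\C_+$. By the last bound, $\xi(z)$ then has a limit point $y^*\in\C_+$. By \eqref{eq:Fbound}, every subsequence has a further subsequence along which $F_n(x^*,\cdot)$ converges to a holomorphic function $F^*\not\equiv0$ on $\C_+$. Moreover,
\[
|F_n(z,y)-F_n(x^*,y)|\leq|V'(x)-V'(x^*)|+\frac{\E\langle|\theta_z-\theta_{x^*}|(A)\rangle}{\im y}.
\]
As $z\to x^*$, $\theta_z\to\theta_{x^*}$ locally uniformly on $\R\setminus\{x^*\}$. Since $\mu(\{x^*\})=0$ and $\|A\|$ is bounded in every $L^p$, the right side tends to $0$ as $z\to x^*$ and $n\to\infty$ jointly.

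Choose an arbitrarily small circle $\Gamma\subset\C_+$ around $y^*$ on which $F^*$ has no zeros. Then $|F_n(z,y)|\geq c>0$ for $y\in\Gamma$, $z$ near $x^*$ and $n$ large. By Lemma \ref{le:F}, $\xi_n(\Omega_n)$ avoids $\Gamma$ if $\varepsilon'$ is small and $L$ is large. The connectedness argument of Proposition \ref{pro:local} gives the local law at $x^*$ along the subsequence. In particular $g(z)\to V'(x^*)-y^*$ as $z\to x^*$.

We have shown that $\im g$ has a limit at every real point, so $\mu$ has a continuous density $\rho$. We have also shown that $g$ extends continuously to $\{\rho>0\}$, and that at each point of this set every subsequence has a further subsequence satisfying the local law with value $g(x^*)$. Proposition \ref{pro:sine} now gives \eqref{eq:sine}, locally uniformly on $\{\rho>0\}$.
\end{proof}

\end{document}
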